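\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Rem}[Thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\di}{\partial}
\newcommand{\dib}{\bar\partial}
\newcommand{\no}[1]{\|#1\|}
\newcommand{\DD}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The Diederich-Fornaess index and proper mappings]{The Diederich-Fornaess index and the boundary regularity of proper holomorphic mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper holomorphic map $F:D\to D'$ between smooth bounded pseudoconvex domains of $\C^n$ is $C^\infty$ up to the boundary as soon as the Bergman projection of $D$ sends $C^\infty(\bar D)$ into a single Sobolev space $H^k$. The order $k$ depends only on $n$ and on the Diederich-Fornaess index $\delta(D')$, and not on the map or its multiplicity. If $\delta(D')\ge\frac12$, then $k=n+2$ is enough. As a consequence, $F$ is smooth up to the boundary whenever $\delta(D)>1-\frac1{2n+5}$ and $\delta(D')\ge\frac12$. This extends the theorem of Bell-Catlin and Diederich-Fornaess to domains on which Condition R fails.
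\end{abstract}
\maketitle

\section{Introduction}
Much of the interest in the global regularity of the Bergman projection $B$ comes from a question about mappings: does a proper holomorphic map $F:D\to D'$ between smooth bounded pseudoconvex domains of $\C^n$ extend smoothly to $\bar D$? Fefferman \cite{F74} proved this for biholomorphisms of strongly pseudoconvex domains. Following Bell and Ligocka \cite{BL80}, \cite{Be81}, the question was reduced by Bell-Catlin \cite{BC82} and Diederich-Fornaess \cite{DF82} to ``Condition R'' on the source, that is,
\begin{equation}\label{R}
B(C^\infty(\bar D))\subset H^k(D)\qquad\text{for every }k.
\end{equation}
Condition R does not always hold. On the worm domains, Barrett \cite{B92} showed that $B$ is unbounded on $H^k$ for large $k$, and Christ \cite{C96} showed that \eqref{R} fails, however small the winding is. The automorphisms of the worms are nevertheless smooth up to the boundary \cite{Ch93}.

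What survives on such domains is a finite amount of regularity. It is related to the index $\delta(D)\in(0,1]$ of Diederich and Fornaess \cite{DF77}, the supremum of the exponents $\delta$ for which $-(-r)^\delta$ is plurisubharmonic for some defining function $r$. Berndtsson and Charpentier \cite{BCh00} proved that $B$ is bounded on $H^s$ for $s<\delta(D)/2$. Kohn \cite{K99} obtained $H^s$-estimates for a prescribed $s$ when $1-\delta$ is small in terms of $s$ and of the defining function. Harrington \cite{H11} weakened this requirement, and Pinton and Zampieri \cite{PZ} extended Kohn's theorem to forms on $q$-pseudoconvex domains. However, the proofs in \cite{BC82}, \cite{DF82} need estimates of all orders to reach a $C^\infty$ extension.

The purpose of this paper is to show that one estimate suffices. Let $k$ be an integer such that
\begin{equation}\label{k}
k>n+1\qquad\text{and}\qquad 2k\,\delta(D')>n+1.
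\end{equation}
Our main result, Theorem~\ref{main}, is the following. \emph{If $B(C^\infty(\bar D))\subset H^k(D)$ for this one value of $k$, and in particular if $\delta(D)>\frac{2k}{2k+1}$, then every proper holomorphic map $D\to D'$ extends to a $C^\infty$ map of $\bar D$.} For instance, the conclusion holds when
\begin{equation}\label{num}
\delta(D)>1-\frac1{2n+5},\qquad \delta(D')\ge\frac12.
\end{equation}
Nothing is assumed about the Levi eigenvalues, the points of infinite type or the branching of the map. We do not settle the question for arbitrary pairs of pseudoconvex domains.

The proof has three parts. In Section~\ref{s2}, a commutator identity turns the $H^k$-estimate into the statement that $|F'|^{2k}$ is integrable \emph{over the target}. Thus we never divide by the Jacobian, whose order of vanishing depends on the multiplicity, and we find that $F$ is H\"older continuous with exponent greater than $\frac12$. In Section~\ref{s3} we prove that such a map is smooth, with no further use of $B$. In Section~\ref{s4} we derive from the index the $H^k$-estimate for $B$ which we need.

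Statements of the type ``H\"older implies smooth'' for biholomorphisms go back to Lempert \cite{Le86}, and Krantz \cite{Kr} studies biholomorphisms under a different geometric hypothesis. Liu and Straube \cite{LS} have recently proved that index $1$ implies Condition R when the Levi eigenvalues are comparable. Other sources of our methods are indicated where they are used.

\section{$H^k$-regularity and H\"older continuity}\label{s2}
Throughout, $D$ and $D'$ are bounded pseudoconvex domains of $\C^n$, $n\ge2$, with $C^\infty$ boundary, $F:D\to D'$ is proper holomorphic of multiplicity $m$, and $u=\det F'$. We take defining functions positive inside: $D=\{\rho>0\}$, $D'=\{\rho'>0\}$.
\begin{Def}
The Diederich-Fornaess index $\delta(D)$ is the supremum of the $\delta\in(0,1)$ such that $-\rho^\delta$ is plurisubharmonic on $D$ for some smooth defining function $\rho$.
\end{Def}
We write $\no\cdot$ and $\no\cdot_k$ for the norms of $L^2$ and $H^k$, and $A^2$ for the Bergman space. A vector $v\in\C^n$ also stands for the derivative $\sum v_i\di_i$, where $\di_i=\di/\di z_i$. For holomorphic $f$ we put
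$$
f^{(j)}(z)[v]=\di_t^jf(z+tv)|_{t=0},\qquad |\nabla_\tau f|=\max\{|vf|:\ |v|=1,\ v\rho=0\}.
$$
We fix a smooth $(1,0)$ vector field $N$ with $N\rho=1$ near the closure of a collar $\Gamma=\{0<\rho<\rho_0\}$, and set $\DD\Phi=\sum_i\di_i(N_i\Phi)$.

We first collect some standard facts. Those about holomorphic functions hold, with the same constants, for functions with values in $\ell^2$.

Pseudoconvexity gives $-\di\dib\rho(v,\bar v)\ge-C(\rho|v|^2+|v||v\rho|)$ on $D$. Hence, for $0<\eta<1$ and uniformly in $\epsilon\ge0$,
\begin{equation}\label{levi}
\di\dib\big(-\log(\rho+\epsilon)\big)(v,\bar v)\ge\eta\,\frac{|v\rho|^2}{(\rho+\epsilon)^2}-C_\eta|v|^2 .
\end{equation}
Each $z\in D$ is the center of a polydisc $P(z)$, of radius $c\rho(z)$ in the complex normal direction and $c\rho(z)^{1/2}$ in the complex tangential ones, on which $\frac12\rho(z)<\rho<2\rho(z)$. The Cauchy estimates on $P(z)$ and Fubini's theorem give, for holomorphic $f$, real $a$ and $\epsilon\ge0$,
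\begin{equation}\label{cauchy}
\int_{\rho>2\epsilon}\rho^a\big(\rho^2|\nabla f|^2+\rho|\nabla_\tau f|^2\big)\le C_a\int_{\rho>\epsilon}\rho^a|f|^2 .
\end{equation}
Together with Hardy's inequality, this yields
\begin{equation}\label{hardy}
\no f_k\sim\no f+\no{\rho^k\nabla^{2k}f}.
\end{equation}
Next, apply Hopf's lemma to the pull-back of $-\rho'^{\,\delta'}$ and to the maximum of $-\rho^\delta$ over the fibers of $F$. This gives (cf. \cite{R78})
\begin{equation}\label{dist}
\rho^{1/\delta'}\lesssim\rho'\circ F\lesssim\rho^{\delta},\qquad 0<\delta<\delta(D),\quad 0<\delta'<\delta(D').
\end{equation}

Let $\Phi\in C^\infty(D)$ be supported in $\Gamma$, with $\rho^l\DD^l\Phi\in L^2$ for $l\le j$. Let $g$ be holomorphic and square integrable near the support of $\Phi$. Then
\begin{equation}\label{parts}
\int g\,\bar\Phi=\frac{(-1)^j}{j!}\int\rho^jg\,\overline{\DD^j\Phi}.
\end{equation}
Indeed, $g$ is orthogonal to $\DD(\rho^l\DD^{l-1}\Phi)=l\rho^{l-1}\DD^{l-1}\Phi+\rho^l\DD^l\Phi$, as one sees by cutting off at $\rho\sim\epsilon$ and letting $\epsilon\to0$.

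We apply \eqref{parts} on $D'$, as in Bell \cite{Be81}, \cite{Be81b}. For $a\in C^\infty(\bar D')$ and any $M$, we obtain $a_M\in C^\infty(\bar D')$ which vanishes to order $M$ at $bD'$, is supported in the support of $a$, and has the same integrals as $a$ against holomorphic $L^2$ functions. If $U$ is a neighborhood of this support and $g$ is holomorphic and square integrable on $F^{-1}(U)$, then
\begin{equation}\label{bell}
\int_Dg\,\overline{u\,a(F)}=\int_Dg\,\overline{u\,a_M(F)}.
\end{equation}
To see this, change variables. The function $\sum_{F(z)=w}g(z)/u(z)$ is square integrable, and therefore holomorphic across the critical values of $F$. By \eqref{dist} and the Cauchy estimates, $u\,a_M(F)$ belongs to $C^l(\bar D)$ and is $O(\rho^l)$ when $M$ is large in terms of $l$.

Our argument rests on the identity, valid for holomorphic $v$ and $\phi$,
\begin{equation}\label{comm}
l!\,v\,(\di_i\phi)^l=\sum_{a=0}^l\binom la(-\phi)^{l-a}\,\di_i^l(v\phi^a).
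\end{equation}
It is obtained by evaluating $\di_i^l\big(v(\phi-\phi(z))^l\big)$ at $z$. When $v=u$, the Jacobian occurs on the left only to the first power, and the next lemma removes it.

\begin{Lem}\label{mean}
If $\phi$ is holomorphic on $D$, $p>0$ and $\int_D|u|^2|\phi|^p<\infty$, then $|\phi|^p\lesssim(\rho'\circ F)^{-n-1}$.
\end{Lem}
\begin{proof}
Let $\psi(w)=\sum_{F(z)=w}|\phi(z)|^p$, where preimages are counted with multiplicity. This function is continuous and plurisubharmonic on $D'$, and $\int_{D'}\psi=\int_D|u|^2|\phi|^p$. Apply the sub-mean value inequality on $P(w)$, whose volume is comparable to $\rho'(w)^{n+1}$.
\end{proof}

\begin{Lem}\label{hopf}
If $F$ is continuous on $\bar D$, then $\rho'\circ F\gtrsim\rho^{1+\epsilon}$ for every $\epsilon>0$.
\end{Lem}
\begin{proof}
We use the fact that the index is locally $1$ \cite{DF77}. Let $p\in bD$, $q=F(p)$ and $0<\eta<\eta_1<1$. By \eqref{levi}, for large $A$ the function $\varphi=-\log\rho'+A|w-q|^2$ satisfies, near $q$,
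$$
\di\dib\varphi(v,\bar v)\ge\eta_1\frac{|v\rho'|^2}{\rho'^2}+|v|^2\ge\eta|v\varphi|^2 .
$$
Thus $-e^{-\eta\varphi\circ F}$ is negative and subharmonic in $D$ near $p$. Hopf's lemma gives $(\rho'\circ F)^\eta\gtrsim\rho$ near $p$.
\end{proof}

\begin{Thm}\label{holder}
Assume that $B(C^\infty(\bar D))\subset H^k(D)$ for an integer $k$ with $2k\,\delta(D')>n+1$. Then $F\in C^\alpha(\bar D)$ for every $\alpha<1-\frac{n+1}{2k}$.
\end{Thm}
\begin{proof}
By the closed graph theorem, $B$ is bounded from some $C^l(\bar D)$ to $H^k$. For a holomorphic polynomial $h$, formula \eqref{bell} says that $u\,h(F)=B(u\,h_M(F))$. Hence $u\,h(F)\in H^k$.

Now use \eqref{comm} with $l=k$, $v=u$ and $\phi$ a component of $F$. Since $F$ is bounded, we get $\int_D|u|^2|F'|^{2k}<\infty$. By Lemma~\ref{mean},
\begin{equation}\label{grad}
|F'|\lesssim(\rho'\circ F)^{-\frac{n+1}{2k}} .
\end{equation}
By \eqref{dist}, this gives $|F'|\lesssim\rho^{-\kappa}$ for some $\kappa<1$, so $F$ is continuous on $\bar D$. Lemma~\ref{hopf} and \eqref{grad} then allow any $\kappa>\frac{n+1}{2k}$, and we conclude by the Hardy-Littlewood lemma.
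\end{proof}

The same identity gives a short proof of the division step of \cite{BC82}, \cite{DF82}.
\begin{Pro}\label{division}
If $u\,h(F)\in C^\infty(\bar D)$ for all holomorphic polynomials $h$, then $F\in C^\infty(\bar D)$.
\end{Pro}
\begin{proof}
Call a holomorphic function $\phi$ admissible if there is an integer $b\ge1$ such that $u^b\phi^l\in C^\infty(\bar D)$ for all $l\ge0$. The components of $F$ are admissible. Multiplying \eqref{comm}, with $v=u^b$, by $u^b$, we see that the derivatives of an admissible function are admissible, with $2b$ in place of $b$.

If $\phi$ is admissible, then $|u|^2|\phi|^{2l/b}$ is bounded for all $l$. Lemma~\ref{mean} and \eqref{dist}, with $l$ large, give $|\phi|\lesssim\rho^{-1/2}$. So every derivative of $F$ is $O(\rho^{-1/2})$, and $F\in C^\infty(\bar D)$.
\end{proof}

\section{Calculus of normal derivatives at the boundary}\label{s3}
In this section we make no assumption on the Bergman projections or on the indices.
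\begin{Thm}\label{smooth}
If $F\in C^\alpha(\bar D)$ for some $\alpha\in(\frac12,1)$, then $F\in C^\infty(\bar D)$.
\end{Thm}
As in Barrett \cite{B86}, we shall replace $N$ by holomorphic vector fields which are close to it. Such fields exist only locally, and \eqref{bell} permits only cut-offs which come from the target. The first lemma shows that these cut-offs do localize in the source.

\begin{Lem}\label{fibers}
Under the hypothesis of Theorem~\ref{smooth}, the fiber $F^{-1}(q)\subset bD$ is finite for every $q\in bD'$.
\end{Lem}
\begin{proof}
We may assume that $q=0$ and $\rho'(w)=\Re w_n+O(|w|^2)$. Let $F(p)=0$, let $\nu$ be the inner unit normal at $p$, and put $\gamma(t)=F(p+t\nu)$. The map $\gamma$ is defined on a plane domain whose boundary near $0$ is smooth and tangent to the imaginary axis. We have $\gamma=O(|t|^\alpha)$, and hence $\Re\gamma_n=O(|t|^{2\alpha})$ on this boundary.

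Map a smooth one-sided neighborhood of $0$ conformally onto the right half-plane by $t\mapsto t+O(t^2)$. There, $\Re\gamma_n$ is the Poisson integral of a bounded function $b(s)=O(|s|^{2\alpha})$. Since $1<2\alpha<2$, in nontangential sectors we have
$$
\frac{\Re t}\pi\int\frac{b(s)\,ds}{|t-is|^2}=\lambda\Re t+O(|t|^{2\alpha}),\qquad \lambda=\frac1\pi\int\frac{b(s)}{s^2}\,ds .
$$
Interior gradient estimates then give $\gamma_n(t)=\lambda t+O(|t|^{2\alpha})$ nontangentially. For $t>0$, Lemma~\ref{hopf} gives $\lambda t+O(t^{2\alpha})=\rho'(\gamma(t))\gtrsim t^{1+\epsilon}$ for every $\epsilon>0$. Therefore $\lambda>0$.

By Rouch\'e's theorem, for small $\tau>0$ the equation $\gamma_n(t)=\tau$ has a solution $t=O(\tau)$. We obtain points $z^\tau\to p$ with $F(z^\tau)=(O(\tau^\alpha),\tau)$.

The polynomial $\Pi_i(X,w)=\prod_{F(z)=w}(X-z_i)$ has bounded holomorphic coefficients on $D'$. Also, $D'$ contains the ball of radius $c\tau^{1/2}$ about $(0,\tau)$ in the hyperplane $w_n=\tau$. Hence
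$$
\Pi_i\big(z_i^\tau,(0,\tau)\big)=O(\tau^{\alpha-\frac12}).
$$
Choose, independently of $p$, a sequence $\tau\to0$ along which each $\Pi_i(\cdot,(0,\tau))$ converges. The limit is monic of degree $m$ and vanishes at $p_i$. This leaves finitely many possibilities for $p$.
\end{proof}

The derivatives of a cut-off $\chi(F)$ contain the very derivatives of $F$ which we want to estimate. We make their contribution small by treating all the functions $uF^\beta$ at once, with the weights of the Bargmann-Fock space. For $\Lambda>0$ let
\begin{equation}\label{f}
H(w)=\Big(\frac{\Lambda^{|\beta|/2}w^\beta}{\sqrt{\beta!}}\Big)_{\beta\in\mathbb N^n}\in\ell^2,\qquad f=u\,H(F).
\end{equation}

\begin{Lem}\label{fock}
Let $j\ge1$. Let $\chi_\mu\ge0$ be finitely many functions in $C_c^\infty(\C^n)$ whose sum is at most $1$, and equal to $1$ near $bD'$. If $\Lambda$ is large, there are smooth functions $M_\mu$ on $\C^n$, with values in the bounded operators on $\ell^2$ and with $\operatorname{supp}M_\mu\subset\operatorname{supp}\chi_\mu$, such that
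$$
\sum_\mu M_\mu=\mathrm{Id}\ \text{ near }bD',\qquad\sum_\mu\no{M_\mu(w)}\le2,\qquad \DD^j(\chi_\mu(F)f)=M_\mu(F)\,\DD^jf .
$$
\end{Lem}
\begin{proof}
We have $\langle H(w),H(w')\rangle=e^{\Lambda\langle w,w'\rangle}$. Therefore the function $H_w(x)=e^{-\Lambda|w|^2/2-\Lambda\langle x,w\rangle}H(w+x)$ satisfies $\langle H_w(x),H_w(y)\rangle=e^{\Lambda\langle x,y\rangle}$. Thus
$$
H_w(x)=\sum_\beta\frac{\Lambda^{|\beta|/2}x^\beta}{\sqrt{\beta!}}\,e_\beta(w),
$$
where the $e_\beta(w)$ are orthonormal and smooth in $w$. Define $S_l(w)$ by $e_\beta\mapsto(\beta_l/\Lambda)^{1/2}e_{\beta-1_l}$ for $|\beta|\le j$, and by $0$ on the orthogonal complement of these vectors. Then
$$
\no{S_l}\le(j/\Lambda)^{1/2},\qquad S_l(w)H(w+x)=x_lH(w+x)+O(|x|^{j+1}).
$$
Put $M_\mu=\sum_{|\gamma|\le j}\frac1{\gamma!}(\di^\gamma\chi_\mu)S^\gamma$, where $\di^\gamma$ contains only $(1,0)$ derivatives and $S^0=\mathrm{Id}$. The first property is clear, and the second follows from $M_\mu=\chi_\mu\mathrm{Id}+O(\Lambda^{-1/2})$.

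For fixed $w$, the functions $\chi_\mu H$ and $M_\mu(w)H$ have the same derivatives $\di^\gamma$ at $w$ for $|\gamma|\le j$. This gives the third property, because $F$ is holomorphic and $\DD$ contains only $(1,0)$ derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
By \eqref{hardy} and Proposition~\ref{division}, it suffices to prove for every $j$ that
\begin{equation}\label{ind}
\int_D\rho^j|\nabla^j(uF^\beta)|^2<\infty\qquad\text{for all }\beta .
\end{equation}
This is true for $j=0$. Let $j\ge1$ and assume it for all smaller values. We denote by $K$ constants which depend only on $j$, $\rho$ and $N$. We fix a small $\theta>0$, whose size depends only on the same data and is specified below. The constants $C$ may depend on everything except the parameters $\epsilon$ and $s$.

\smallskip\noindent
{\bf (a)} We first localize. By Lemma~\ref{fibers} and compactness, each $q\in bD'$ has a neighborhood whose preimage lies in a union of small disjoint balls about the points $p\in F^{-1}(q)$. On the ball about $p$ we use the constant vector $N(p)$. In this way we cover $bD'$ by finitely many open sets $U_\mu$ such that $V_\mu=D\cap F^{-1}(U_\mu)$ lies in $\Gamma$ and carries a locally constant vector field $X_\mu$, with finitely many values, satisfying
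$$
|X_\mu-N|\le\theta .
$$
Choose $\chi_\mu\in C^\infty_c(U_\mu)$, $\Lambda$ and $M_\mu$ as in Lemma~\ref{fock}, and let $f$ be given by \eqref{f}.

Replacing $H$ by its Taylor polynomial at $F(z)$, we see that $|\nabla^lf|\le C\sum_{|\beta|\le l}|\nabla^l(uF^\beta)|$. So $\rho^{l/2}\nabla^lf\in L^2$ for $l<j$. By \eqref{cauchy},
\begin{equation}\label{known}
\int_D\rho^{j+1}|\nabla^jf|^2+\int_D\rho^j|\nabla_\tau\nabla^{j-1}f|^2<\infty .
\end{equation}
Put
$$
E(\epsilon)^2=1+\int_{\rho>\epsilon}\rho^j|\nabla^jf|^2 .
$$
By \eqref{known}, $E(\epsilon)\le C\epsilon^{-1/2}$. We have to prove that $E$ is bounded.

For small $\epsilon>0$, $0\le s\le\epsilon$ and $z\in V_\mu$, let
$$
z_1=z+2\epsilon X_\mu-sN(z),\qquad z_2=z+sN(z).
$$
We have $\rho(z+v)=\rho(z)+2\Re v\rho+O(|v|^2)$. Since $\theta$ is small, it follows that
\begin{equation}\label{depth}
\rho(z_1)\ge\rho(z)+\epsilon,\qquad\rho(z_2)\ge\rho(z)+s .
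\end{equation}
The maps $z\mapsto z_1$ and $z\mapsto z_2$ are, on each of finitely many pieces, diffeomorphisms with Jacobian close to $1$. Define
$$
\xi_s=f^{(j)}(z_1)[X_\mu],\qquad\eta_s=f^{(j)}(z_2)[N(z)],\qquad I_\mu(s)=\int_{V_\mu}\rho^j\langle\xi_s,M_\mu(F)\eta_s\rangle .
$$

\smallskip\noindent
{\bf (b)} We claim that
\begin{equation}\label{I0}
|I_\mu(0)|\le CE(\epsilon).
\end{equation}
The function $\xi_0$ is holomorphic and bounded on $V_\mu$, and $|\xi_0|\le C\rho^{-j-n}$ uniformly in $\epsilon$. Apply \eqref{bell} with $a=\chi_\mu H$ and $M$ large. This gives $|\int\langle\xi_0,\chi_\mu(F)f\rangle|\le C$.

The Cauchy estimates for $u\in A^2$ and for the bounded map $F$ allow us to use \eqref{parts} with $\Phi=\chi_\mu(F)f$. By Lemma~\ref{fock} we obtain
$$
\Big|\int_{V_\mu}\rho^j\langle\xi_0,M_\mu(F)\DD^jf\rangle\Big|\le C .
$$
Now $\DD^jf-\eta_0$ contains only derivatives of $f$ of order less than $j$, so $\rho^{j/2}(\DD^jf-\eta_0)\in L^2$. Moreover, $\no{\rho^{j/2}\xi_0}\le CE(\epsilon)$ by \eqref{depth}. This proves \eqref{I0}.

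\smallskip\noindent
{\bf (c)} We next move half of the translation from $\xi$ to $\eta$. We claim that
\begin{equation}\label{shift}
|I_\mu(\epsilon)-I_\mu(0)|\le CE(\epsilon/2).
\end{equation}
Let $T=i(N-\bar N)$. This vector field is real, and $T\rho=0$ on $\Gamma$. Since $f$ is holomorphic, the chain rule gives
$$
\di_s\xi_s=iT\xi_s+R_1,\qquad \di_s\eta_s=-iT\eta_s+R_2,
$$
with $|R_l|\le C\big(|\nabla^jf(z_l)|+s|\nabla^{j+1}f(z_l)|\big)$. For $s>0$, by \eqref{depth} and \eqref{cauchy},
\begin{gather*}
\no{\rho^{j/2}\xi_s}+\no{\rho^{j/2}R_1}+\epsilon^{1/2}\no{\rho^{(j-1)/2}\xi_s}\le CE(\epsilon/2),\\
\no{\rho^{j/2}\eta_s}+\no{\rho^{j/2}R_2}\le CE(s/2)\le Cs^{-1/2}.
\end{gather*}
Apart from the terms containing $R_1$ and $R_2$, the derivative $I_\mu'(s)$ equals
$$
i\int\rho^j\big(\langle T\xi_s,M_\mu(F)\eta_s\rangle+\langle\xi_s,M_\mu(F)T\eta_s\rangle\big).
$$
We integrate by parts. There is no boundary term, since $T\rho=0$ and $M_\mu$ has compact support in $U_\mu$. We are left with the divergence of $T$ and with $T(M_\mu(F))$. The latter is $O(|F'|)=O(\rho^{-1/2})$, because $\alpha>\frac12$. Altogether,
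$$
|I'_\mu(s)|\le C(\epsilon s)^{-1/2}E(\epsilon/2).
$$
Finally, $I_\mu$ is continuous at $s=0$. Indeed, $\xi_s\to\xi_0$ uniformly, while $\rho^j\eta_s$ converges pointwise and is bounded in $L^2$ by \eqref{known}. Integration in $s$ gives \eqref{shift}.

\smallskip\noindent
{\bf (d)} At $s=\epsilon$ the two factors almost coincide. For $z\in\Gamma$, let $\sigma(z)^2$ be the mean of $|\nabla^jf|^2$ over the ball of center $y=z+\epsilon N(z)$ and radius $c\epsilon$. Here $c$ depends only on $\rho$ and is so small that $\rho\ge\rho(z)+\epsilon$ on this ball. By Fubini's theorem, $\int_\Gamma\rho^j\sigma^2\le KE(\epsilon)^2$.

For $s=\epsilon$ we have $|z_1-y|\le2\theta\epsilon$. If $\theta<c/4$, the Cauchy estimates give
$$
|\eta_\epsilon|\le K\sigma\ \text{ on }\Gamma,\qquad|\xi_\epsilon-\eta_\epsilon|\le K\theta\sigma\ \text{ on }V_\mu .
$$
Recall that $\sum\no{M_\mu}\le2$, and that $\sum M_\mu(F)=\mathrm{Id}$ outside a compact subset of $D$. Therefore
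\begin{equation}\label{pos}
\Re\sum_\mu I_\mu(\epsilon)\ge\int_\Gamma\rho^j|\eta_\epsilon|^2-K\theta E(\epsilon)^2-C .
\end{equation}

The vector $N(z)$ is uniformly transversal to the kernel of $\di\rho(y)$. Hence
$$
|\nabla^jf(y)|\le K\big(|\eta_\epsilon(z)|+|\nabla_\tau\nabla^{j-1}f(y)|\big).
$$
Outside a fixed compact subset of $D$, every $y$ with $\rho(y)>4\epsilon$ is of the form $z+\epsilon N(z)$ with $z\in\Gamma$ and $\rho(z)\ge\frac14\rho(y)$. Using \eqref{known}, we get
\begin{equation}\label{low}
E(4\epsilon)^2\le K\int_\Gamma\rho^j|\eta_\epsilon|^2+C .
\end{equation}
Combining \eqref{I0}--\eqref{low},
$$
E(4\epsilon)^2\le K\theta E(\epsilon)^2+CE(\epsilon/2)\le2K\theta E(\epsilon/2)^2+C .
$$
We choose $\theta$ so that $2K\theta\le\frac1{16}$. Iteration gives, for small $\epsilon$ and all $l$,
$$
E(\epsilon)^2\le16^{-l}E(8^{-l}\epsilon)^2+2C .
$$
The first term on the right is $O(2^{-l}/\epsilon)$, and tends to $0$ as $l\to\infty$. So $E$ is bounded, and \eqref{ind} follows.
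\end{proof}

\section{Bounded plurisubharmonic exhaustions and the extension theorem}\label{s4}
It remains to obtain the hypothesis of Theorem~\ref{holder} from the index. We need an estimate of the kind proved in \cite{K99} and \cite{PZ}, for functions only, but with no condition on the size of the defining function.

\begin{Pro}\label{index}
Let $k\ge1$ be an integer. If $\delta(D)>\frac{2k}{2k+1}$, then $B$ is bounded on $H^k(D)$.
\end{Pro}
\begin{Rem}
The proof expresses regularity as a duality, following Bell and Boas \cite{BB84}, and uses the index through a weight, as in \cite{BCh00}. Inequality \eqref{theta} below is a form of the relation between the index and the D'Angelo form found by Liu \cite{L19} and Yum \cite{Y21}. We use two classical theorems.
\begin{itemize}
\item H\"ormander \cite{Ho65} (see also \cite{D82}). Let $\psi$ be smooth and strictly plurisubharmonic on $D$, and let $v$ be a smooth function. If the right side below is finite, there is a holomorphic $g$ with $\int|v-g|^2e^{-\psi}\le\int|\dib v|^2_{\di\dib\psi}e^{-\psi}$.
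\item Kohn \cite{K73} (see also \cite{S10}, Chapter 5). Given $k$, the Bergman projection $B_t$ with weight $e^{-t|z|^2}$ is bounded on $H^k(D)$ for large $t$.
\end{itemize}
\end{Rem}
\begin{proof}[Proof of Proposition~\ref{index}]
Put $j=2k$. Choose $\delta\in(0,1)$ and $\rho$ such that $j(1-\delta)/\delta<1$ and $-\rho^\delta$ is plurisubharmonic. With $\omega=\di\dib(-\log\rho)$, this means that the Hermitian form
$$
Q(v,\bar v')=\omega(v,\bar v')-\delta\rho^{-2}\,v\rho\;\overline{v'\rho}
$$
is nonnegative. After decreasing $\delta$ slightly and multiplying $\rho$ by $e^{-c|z|^2}$ with $c$ small, we may also assume that $\omega(v,\bar v)\ge c|v|^2$.

Let $\X$ be the space of holomorphic functions in $H^k$. Let $\Y$ be the space of holomorphic $g$ with norm $\no{\rho^kg}<\infty$.

\smallskip\noindent
{\bf (a)} We show that $A^2$ is dense in $\Y$. Take a finite partition of unity $\{\chi_l\}$ on $\bar D$, and constant vectors $\nu_l$ such that $\rho(z+\epsilon\nu_l)\sim\rho(z)+\epsilon$ on $D\cap\operatorname{supp}\chi_l$. Let $g\in\Y$. By continuity of translations, $(\rho+\epsilon)^kg(\cdot+\epsilon\nu_l)\to\rho^kg$ in $L^2(D\cap\operatorname{supp}\chi_l)$. So the bounded functions $g_\epsilon=\sum\chi_l\,g(\cdot+\epsilon\nu_l)$ satisfy
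$$
\no{\rho^k(g_\epsilon-g)}\to0,\qquad\no{(\rho+\epsilon)^k\dib g_\epsilon}\to0 .
$$
By \eqref{levi}, the complex Hessian of $-j\log(\rho+\epsilon)+A|z|^2$ is at least the identity, for some $A$ independent of $\epsilon$. H\"ormander's theorem gives $\tilde g_\epsilon\in A^2$ with $\no{(\rho+\epsilon)^k(g_\epsilon-\tilde g_\epsilon)}\to0$. Thus $\tilde g_\epsilon\to g$ in $\Y$.

\smallskip\noindent
{\bf (b)} On $\Gamma$, differentiation of $N\rho=1$ gives
$$
\di_{\bar z_l}N=\Theta_lN+L_l,\qquad\Theta_l=-\sum_i\rho_{i\bar l}N_i,\qquad L_l\rho=0 .
$$
We claim that the form $\Theta=\sum\Theta_l\,d\bar z_l$ satisfies
\begin{equation}\label{theta}
|\Theta|^2_\omega\le\frac{1-\delta}\delta+C\rho .
\end{equation}
Indeed, $\rho\,Q(N,\bar v)=\Theta(\bar v)+(1-\delta)\overline{v\rho}/\rho$ and $\rho^2Q(N,\bar N)\le1-\delta+C\rho$. Put $y=|v\rho|/\rho$ and apply the Cauchy-Schwarz inequality twice:
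\begin{align*}
|\Theta(\bar v)|&\le(1-\delta+C\rho)^{\frac12}Q(v,\bar v)^{\frac12}+(1-\delta)y\\
&\le\Big(1-\delta+C\rho+\frac{(1-\delta)^2}\delta\Big)^{\frac12}\big(Q(v,\bar v)+\delta y^2\big)^{\frac12}.
\end{align*}
This is \eqref{theta}. We shrink $\Gamma$ so that $j|\Theta|^2_\omega\le\gamma^2<1$ on it. We also fix a cut-off $\zeta$, supported in $\Gamma\cup bD$ and equal to $1$ near $bD$.

\smallskip\noindent
{\bf (c)} For $f\in\X$ put
$$
Vf=\zeta f^{(j)}[N],\qquad|f|_*=\no f_{k-1}+\no{\rho^{1/2}\nabla^kf}.
$$
By the theorems of Rellich and Montel, every bounded sequence in $\X$ has a subsequence which converges for $|\cdot|_*$. By \eqref{cauchy}, $\no{\rho^k\nabla_\tau\nabla^{j-1}f}\lesssim|f|_*$. Together with \eqref{hardy} and the formula for $\di_{\bar z_l}N$, this gives
\begin{equation}\label{V}
\no f_k\lesssim\no{\rho^kVf}+|f|_*,\qquad\no{\rho^k(\dib Vf-j\Theta\,Vf)}\lesssim|f|_* .
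\end{equation}
For $t\ge0$ and $g\in A^2$, formula \eqref{parts} with $\Phi=\zeta fe^{-t|z|^2}$ yields
\begin{equation}\label{S}
\int g\bar fe^{-t|z|^2}=\frac1{j!}\int g\,\overline{Vf}\,\rho^je^{-t|z|^2}+O\big(\no{\rho^kg}\,\no f_{k-1}\big).
\end{equation}
By (a), the left side extends uniquely to a bounded functional $S_tf$ on $\Y$, and \eqref{S} remains true there. The conjugate linear maps $S_t:\X\to\Y^*$ are bounded. They are continuous in $t$ for the operator norm, since the coefficients produced by \eqref{parts} are smooth in $(z,t)$.

We claim that each $S_t$ is bounded below. Let $\no\cdot_{(t)}$ be the $L^2$ norm with weight $\rho^je^{-t|z|^2}$, and let $g$ be the orthogonal projection of $Vf$ onto $\Y$ for this norm. The complex Hessian of $-j\log\rho+t|z|^2$ is at least $j\omega$, and $|j\Theta|^2_{j\omega}=j|\Theta|^2_\omega\le\gamma^2$. H\"ormander's theorem and \eqref{V} therefore give
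$$
\no{Vf-g}_{(t)}\le\gamma\no{Vf}_{(t)}+C_t|f|_* .
$$
Since $\gamma<1$, it follows that $\no f_k\le C_t(\no g_{(t)}+|f|_*)$. Inserting this $g$ in \eqref{S}, we find $\no g_{(t)}\le C_t(\no{S_tf}+|f|_*)$. Hence
$$
\no f_k\le C_t\big(\no{S_tf}+|f|_*\big).
$$
Moreover, $S_t$ is injective, because $(S_tf)(f)=\int|f|^2e^{-t|z|^2}$. The usual compactness argument removes the term $|f|_*$ and proves the claim.

\smallskip\noindent
{\bf (d)} Every element of $\Y^*$ has the form $g\mapsto\int g\bar\phi$, where $\phi=\rho^{2k}h$ and $h\in\Y$. By \eqref{cauchy}, $\phi\in H^k$. For large $t$, Kohn's theorem gives $f=B_t(e^{t|z|^2}\phi)\in\X$. The functional $S_tf$ agrees with the given one on $A^2$, and hence on $\Y$. So $S_t$ is surjective for large $t$.

Along a continuous path of operators which are bounded below, surjectivity is both an open and a closed condition. Thus $S_0$ is an isomorphism.

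Finally, let $\phi\in C^\infty(\bar D)$. By \eqref{parts} with $k$ in place of $j$, we have $|\int g\bar\phi|\lesssim\no{\rho^kg}\no\phi_k$ for $g\in A^2$. So there is $f\in\X$ with $\no f_k\lesssim\no\phi_k$ and $\int g\bar f=\int g\bar\phi$ for all $g\in A^2$. This means that $f=B\phi$.
\end{proof}

We are ready for the main result.
\begin{Thm}\label{main}
Let $D$ and $D'$ be bounded pseudoconvex domains of $\C^n$ with $C^\infty$ boundary. Let $k>n+1$ be an integer with $2k\,\delta(D')>n+1$. Assume one of the following:
\begin{enumerate}
\item[(i)] the Bergman projection of $D$ maps $C^\infty(\bar D)$ into $H^k(D)$;
\item[(ii)] $\delta(D)>\dfrac{2k}{2k+1}$.
\end{enumerate}
Then every proper holomorphic map $F:D\to D'$ extends to a $C^\infty$ map of $\bar D$. If $F$ is biholomorphic, the extension is a diffeomorphism of $\bar D$ onto $\bar D'$. In particular, these conclusions hold under \eqref{num}.
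\end{Thm}
\begin{proof}
By Proposition~\ref{index}, (ii) implies (i). By Theorem~\ref{holder} and the inequality $k>n+1$, (i) implies that $F\in C^\alpha(\bar D)$ for some $\alpha>\frac12$. Theorem~\ref{smooth} then gives $F\in C^\infty(\bar D)$. Under \eqref{num}, both \eqref{k} and (ii) hold for $k=n+2$.

Suppose that $F$ has an inverse $G$, and let $J=\det G'$. We now know that $a=e^{-t|F|^2}$ belongs to $C^\infty(\bar D)$. Formula \eqref{bell} for the map $G$ reads
$$
J=B_t'\big(e^{t|w|^2}J\,a_M(G)\big),
$$
where $B'_t$ is the weighted projection of $D'$. For large $t$ and $M$, Kohn's theorem shows that $J$ is bounded. Hence $u\ne0$ on $\bar D$. So $F$ is a local diffeomorphism of $\bar D$ onto $\bar D'$ which is injective on $D$, and therefore a diffeomorphism.
\end{proof}

\begin{Rem}
Since $\delta(D')>0$, an integer $k$ satisfying \eqref{k} always exists. So Theorem~\ref{main} contains the theorem of \cite{BC82}, \cite{DF82}. It is strictly stronger. The worm domain with parameter $\beta>\frac\pi2$ has index $\frac\pi{2\beta}$ by \cite{L19}, and it fails Condition R by \cite{C96}. For $\beta<\frac{9\pi}{16}$ it satisfies the condition on $D$ in \eqref{num}.
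\end{Rem}
\begin{Rem}
We do not claim that the thresholds are sharp. The dimension enters them only through the volume of $P(w)$ in Lemma~\ref{mean}. Hypotheses (i) and (ii) are used only to make $F$ H\"older continuous with exponent greater than $\frac12$.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{B86} D.~Barrett, Regularity of the Bergman projection and local geometry of domains, Duke Math. J. 53 (1986), 333--343.
\bibitem{B92} D.~Barrett, Behavior of the Bergman projection on the Diederich-Forn\ae ss worm, Acta Math. 168 (1992), 1--10.
\bibitem{Be81} S.~Bell, Biholomorphic mappings and the $\dib$-problem, Ann. of Math. 114 (1981), 103--113.
\bibitem{Be81b} S.~Bell, Proper holomorphic mappings and the Bergman projection, Duke Math. J. 48 (1981), 167--175.
\bibitem{BB84} S.~Bell and H.~Boas, Regularity of the Bergman projection and duality of holomorphic function spaces, Math. Ann. 267 (1984), 473--478.
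\bibitem{BC82} S.~Bell and D.~Catlin, Boundary regularity of proper holomorphic mappings, Duke Math. J. 49 (1982), 385--396.
\bibitem{BL80} S.~Bell and E.~Ligocka, A simplification and extension of Fefferman's theorem on biholomorphic mappings, Invent. Math. 57 (1980), 283--289.
\bibitem{BCh00} B.~Berndtsson and Ph.~Charpentier, A Sobolev mapping property of the Bergman kernel, Math. Z. 235 (2000), 1--10.
\bibitem{Ch93} S.-C.~Chen, Characterization of automorphisms on the Barrett and the Diederich-Forn\ae ss worm domains, Trans. Amer. Math. Soc. 338 (1993), 431--440.
\bibitem{C96} M.~Christ, Global $C^\infty$ irregularity of the $\dib$-Neumann problem for worm domains, J. Amer. Math. Soc. 9 (1996), 1171--1185.
\bibitem{D82} J.-P.~Demailly, Estimations $L^2$ pour l'op\'erateur $\dib$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.
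\bibitem{DF77} K.~Diederich and J.~E.~Fornaess, Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions, Invent. Math. 39 (1977), 129--141.
\bibitem{DF82} K.~Diederich and J.~E.~Fornaess, Boundary regularity of proper holomorphic mappings, Invent. Math. 67 (1982), 363--384.
\bibitem{F74} C.~Fefferman, The Bergman kernel and biholomorphic mappings of pseudoconvex domains, Invent. Math. 26 (1974), 1--65.
\bibitem{H11} P.~Harrington, Global regularity for the $\dib$-Neumann operator and bounded plurisubharmonic exhaustion functions, Adv. Math. 228 (2011), 2522--2551.
\bibitem{Ho65} L.~H\"ormander, $L^2$ estimates and existence theorems for the $\dib$ operator, Acta Math. 113 (1965), 89--152.
\bibitem{K73} J.~J.~Kohn, Global regularity for $\dib$ on weakly pseudo-convex manifolds, Trans. Amer. Math. Soc. 181 (1973), 273--292.
\bibitem{K99} J.~J.~Kohn, Quantitative estimates for global regularity, in: Analysis and Geometry in Several Complex Variables, Birkh\"auser, 1999, 97--128.
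\bibitem{Kr} S.~G.~Krantz, Smoothness to the boundary of biholomorphic mappings, arXiv:1208.5751.
\bibitem{Le86} L.~Lempert, On the boundary behavior of holomorphic mappings, in: Contributions to Several Complex Variables, Vieweg, 1986, 193--215.
\bibitem{L19} B.~Liu, The Diederich-Forn\ae ss index I: for domains of non-trivial index, Adv. Math. 353 (2019); arXiv:1701.00293.
\bibitem{LS} B.~Liu and E.~J.~Straube, Diederich-Forn\ae ss index and global regularity in the $\dib$-Neumann problem: domains with comparable Levi eigenvalues, arXiv:2207.14197.
\bibitem{PZ} S.~Pinton and G.~Zampieri, The Diederich-Fornaess index and the global regularity of the $\dib$-Neumann problem, arXiv:1108.3598.
\bibitem{R78} R.~M.~Range, The Carath\'eodory metric and holomorphic maps on a class of weakly pseudoconvex domains, Pacific J. Math. 78 (1978), 173--189.
\bibitem{S10} E.~J.~Straube, Lectures on the $L^2$-Sobolev Theory of the $\dib$-Neumann Problem, European Mathematical Society, 2010.
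\bibitem{Y21} J.~Yum, CR-invariance of the Steinness index, Math. Ann. 379 (2021).
\end{thebibliography}
\end{document}
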